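\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\bb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
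\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\coinv}{coinv}
\DeclareMathOperator{\wt}{wt}

\title{A Shuffle Theorem for Paths Under Any Convex Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the shuffle theorem of Blasiak, Haiman, Morse, Pun and Seelinger
from paths under a line to paths under any convex curve, and we settle their
conjecture that the resulting symmetric function is Schur positive. The
conjecture is true for curves spanning $l\le 5$ columns and false for every
$l\ge 6$. Negut's conjecture on generalized $q,t$-Catalan numbers has the same
threshold.

The formula comes from wall crossing for non-symmetric Hall--Littlewood
polynomials. Lifting it to coherent sheaves on the Springer resolution gives a
cohomology vanishing theorem for all convex curves, which implies positivity
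for $l\le5$. For $l=6$ we exhibit a coefficient equal to $-22$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The shuffle theorem, conjectured in \cite{HHLRU} and proved by Carlsson and
Mellit \cite{CM}, expands $\nabla e_k$ in LLT polynomials attached to Dyck
paths. Mellit \cite{Me} extended it to lines with integer intercepts. Blasiak,
Haiman, Morse, Pun and Seelinger then treated every line. Their main result
\cite[Theorem 5.5.1]{B} is the identity
\begin{equation}\label{e:line}
\omega(D_\bb\cdot 1)=\sum_\lambda t^{a(\lambda)}q^{\dinv_p(\lambda)}\,
\Gc_{\nu(\lambda)}(X;q^{-1}),
\end{equation}
summed over lattice paths $\lambda$ under a line of slope $-p$. Here $D_\bb$
is an element of the elliptic Hall algebra defined by Negut \cite{N}, and
$\bb=(b_1,\dots,b_l)$ lists the numbers of south steps of the highest path in
the $l$ columns $x=0,\dots,l-1$.

It follows from \eqref{e:line} that $\omega(D_\bb\cdot1)$ is Schur positive.
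Conjecture 7.1.1 of \cite{B} asserts that this remains true when the line is
replaced by a convex curve. No formula for that case is proposed there. We
give a formula and decide the conjecture.

Our formula (Theorem \ref{thm:shuffle}) holds for every convex curve and reads
\begin{equation}\label{e:curve}
\omega(D_\bb\cdot 1)=\sum_W t^{a(W)}q^{h(W)+m(W)}(1-q)^{e(W)}\,
\Gc_W(X;q^{-1}).
\end{equation}
The sum is over a finite set of \emph{walks}, and each $\Gc_W$ is an LLT
polynomial. A walk may make a number $e(W)$ of \emph{exchanges}. The walks
without exchanges are the lattice paths under the curve. For a line no
exchange is possible, and \eqref{e:curve} becomes \eqref{e:line} term by term.

The factors $1-q$ leave positivity undecided. We prove that the conjecture is
\emph{true for $l\le5$} (Theorem \ref{thm:positive}) and \emph{false for every
$l\ge6$} (Theorem \ref{thm:negative}). For example, when
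$\bb=(205,164,123,82,41,1)$,
\[
\text{the coefficient of $q^{337}t^{200}s_{(616)}$ in $\omega(D_\bb\cdot1)$
is $-22$.}
\]
Two weaker statements hold for all convex curves and all $l$. The function
$\omega(D_\bb\cdot1)$ is the polynomial part of the Euler characteristic of a
natural complex with no cohomology in positive degrees (Theorem
\ref{thm:vanishing}). Also, its coefficients of $t^0$, $t^1$ and $t^2$ are
Schur positive.

\subsection{Preview of the proofs}

We index the twisted non-symmetric Hall--Littlewood polynomials of \cite{B} by
real vectors, writing them as $\sE[z]$. The Cauchy identity of \cite{B}
reduces \eqref{e:curve} to expanding $x^\bb\sE[z]$ in these polynomials. We do
so by moving $z$ along a segment whose direction records the slopes of the
curve. Each wall crossed contributes one generator of the affine braid group.
Convexity ensures that the product is a positive braid.

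The same braid group acts on coherent sheaves on the Springer resolution. In
\S\ref{s:sheaves} we lift the Cauchy identity to a filtration of the Koszul
complex of the equation $[X,Y]=0$ on pairs of strictly triangular matrices.
Positivity of the braid then kills the cohomology in positive degrees. For
$l\le5$ the equation defines a complete intersection, so there is no
cohomology in negative degrees either.

The counterexample, in \S\S\ref{ss:tableaux}--\ref{ss:counter}, is elementary
and can be read independently. We write the coefficient of the one-row Schur
function as a sum over standard tableaux, and find a range of monomials to
which only one tableau contributes.

\subsection{Further remarks}

(i) The coefficient of the one-row Schur function is the generalized
$q,t$-Catalan number $C_\bb(q,t)$. Gorsky, Hawkes, Schilling and Rainbolt
\cite{GHRS} stated Negut's conjecture that it is positive for weakly
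decreasing $\bb\ge0$, and proved this for $l\le4$. Galashin and Lam \cite{GL}
extended the conjecture of \cite{B} to monotone links. See
\S\ref{ss:previous} for the consequences.

\smallskip
(ii) The later shuffle theorems in \cite{B2,KO} keep a straight boundary.
D'Adderio, Interdonato, Iraci and Pagaria \cite{DIIP} express the operators
$D_\bb$ in the Dyck path algebra. We do not use that description.

\smallskip
(iii) Several ideas come from earlier work. Our walks are a form of folded
alcove walks, as in \cite{RY}. The use of positive braids to bound cohomology
follows Bezrukavnikov and Mirkovi\'c \cite{BM}, and the objects in
\S\ref{ss:exotic} are Bezrukavnikov's exotic sheaves \cite{Be,MR}. Koszul
complexes of commuting triangular matrices appear in work of Ginzburg
\cite{Gi}, Gorsky, Negut and Rasmussen \cite{GNR}, and Ma \cite{Ma}. A
different non-symmetric Cauchy identity is lifted to a filtration in
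\cite{FKMO}.

\smallskip
(iv) For $l\le5$ we do not obtain a cancellation-free combinatorial rule. For
$l\ge6$ we do not classify the individual curves that give positive functions.

\section{Symmetric functions and LLT series}

\subsection{Characters}\label{ss:characters}

We let $S_l$ act on $\RR^l$ by $(w\mu)_{w(i)}=\mu_i$, with simple
transpositions $s_i$ and longest element $w_0$. The unit vectors are $\eps_i$,
and $\one=(1,\dots,1)$. A vector is \emph{dominant} if it is weakly
decreasing. The decreasing and increasing rearrangements of $\mu$ are $\mu_+$
and $\mu_-$. For weights, $\nu\le\mu$ means that $\mu-\nu$ is a sum of roots
$\eps_i-\eps_j$ with $i<j$. Set
\begin{align*}
\mathbf H_q(\phi)&=\sum_{w\in S_l}w\Bigl(\frac{\phi}
{\prod_{i<j}(1-x_j/x_i)(1-qx_i/x_j)}\Bigr),\\
\Hc_\bb&=\mathbf H_q\Bigl(x^\bb\,
\frac{\prod_{i+1<j}(1-qt\,x_i/x_j)}{\prod_{i<j}(1-t\,x_i/x_j)}\Bigr).
\end{align*}
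These are power series in $q,t$ whose coefficients are virtual $\GL_l$
characters. The subscript $\pol$ keeps only the polynomial irreducible
characters. By \cite[Corollary 3.7.2]{B}, the function $\omega(D_\bb\cdot1)$
involves only Schur functions $s_\lambda$ with $\ell(\lambda)\le l$, and
\begin{equation}\label{e:DH}
\omega(D_\bb\cdot1)(x_1,\dots,x_l)=(\Hc_\bb)_{\pol}.
\end{equation}
The reader may take this as the definition of $\omega(D_\bb\cdot1)$. We also
have $D_{\bb,0}\cdot1=D_\bb\cdot1$ \cite[Lemma 3.6.2]{B}.

\subsection{Convex sequences}\label{ss:convex}

A real sequence $\xi=(\xi_0,\dots,\xi_l)$ is \emph{convex} if the vector $p$
with entries $p_i=\xi_{i-1}-\xi_i$ is dominant. We attach to it
\[
b_i=\fl{\xi_{i-1}}-\fl{\xi_i},\qquad f_i=\xi_i-\fl{\xi_i},\qquad
f^+=(f_1,\dots,f_l),\qquad f^-=(f_0,\dots,f_{l-1}).
\]
Thus $f^++p=\bb+f^-$. We call $\bb\in\ZZ^l$ \emph{convex} if it arises in this
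way. The vectors in \cite[Conjecture 7.1.1]{B} are those obtained when, in
addition, $\xi_0\ge\dots\ge\xi_l=0$. They include all weakly decreasing
$\bb\in\NN^l$.

A \emph{wall} in $\RR^l$ is a hyperplane $z_i=k$ or $z_i-z_j=k$, with
$k\in\ZZ$. A point on no wall is \emph{generic}. For such a point $z$, let
$\sigma_z\in S_l$ be the permutation whose values are in the same relative
order as the fractional parts of $z_1,\dots,z_l$.

We call $\xi$ generic if the $f_i$ are non-zero and distinct, and no point of
the segment from $f^+$ to $f^++p$ lies on two walls. Every convex $\bb$ comes
from a generic $\xi$. To see this, add a small positive strictly convex
sequence to $\xi$ and then perturb the result.

\subsection{Non-symmetric Hall--Littlewood polynomials}

The operators
\[
\sT_i=s_i+\frac{q-1}{1-x_{i+1}/x_i}(s_i-1)
\]
on Laurent polynomials satisfy the braid relations and commute with
multiplication by $s_i$-invariant polynomials. Moreover,
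\begin{equation}\label{e:hecke}
\sT_i1=1,\qquad \sT_i^2=(1-q)\sT_i+q,\qquad \sT_i\,x_{i+1}\,\sT_i=q\,x_i.
\end{equation}
Put $\sE_\mu=\sT_w\,x^{\mu_+}$ for any $w$ with $w\mu_+=\mu$. For generic $z$,
with $\mu=\fl z$ and $\sigma=\sigma_z$, put
\[
\sE[z]=q^{c(\sigma,\mu)}\,\sT_\sigma^{-1}\sE_{\sigma\mu},\qquad
c(\sigma,\mu)=\#\{i<j:\sigma(i)>\sigma(j),\ \mu_i<\mu_j\}.
\]
This is the polynomial $E^{\sigma^{-1}}_\mu(x;q^{-1})$ of \cite[\S4.3]{B}.

\subsection{LLT polynomials}

Let $y,z\in\RR^l$ be generic with $z-y\in\NN^l$. We regard the real numbers
$y_i+1,y_i+2,\dots,z_i$ as the boxes of row $i$. A tableau $S$ assigns
positive integers to the boxes, weakly increasing along each row. An inversion
is a pair of boxes $u<v<u+1$ with $S(u)>S(v)$. Define
\[
\Gc_{y,z}(X;q)=\sum_S q^{\mathrm{inv}(S)}x^S,\qquad
h(y,z)=\sum_{i<j}\#\bigl(\{y_i,y_i+1,\dots,z_i\}\cap(y_j,z_j)\bigr).
\]
Then $\Gc_{y,z}$ is the LLT polynomial of the one-row shapes
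$(\fl{z_i})/(\fl{y_i})$, listed in order of increasing fractional part. It
involves only $s_\lambda$ with $\ell(\lambda)\le l$ \cite[Lemma 4.1.6]{B}.

The next proposition restates results of \cite{B} in this notation.

\begin{prop}\label{prop:B}
(i) The coefficient of $x^{\fl z}$ in $\sE[z]$ is $1$.

(ii) If $f_0,\dots,f_l\in(0,1)$ are distinct, then
\[
\frac{\prod_{i+1<j}(1-qt\,x_i/x_j)}{\prod_{i<j}(1-t\,x_i/x_j)}
=\sum_{a\in\NN^{l-1}}t^{|a|}\,\sE[(a,0)+f^+]\;\sE[\one-(0,a)-f^-].
\]

(iii) If $y,z$ are generic and $z-y\in\ZZ^l$, then
$\mathbf H_q(\sE[z]\,\sE[\one-y])_{\pol}$ equals
$q^{h(y,z)}\Gc_{y,z}(x;q^{-1})$ when $z-y\in\NN^l$, and is zero otherwise.
\end{prop}

\begin{proof}
Part (i) is \cite[Corollary 4.3.1]{B}. The substitution
$x_i\mapsto x_{l+1-i}^{-1}$ conjugates $\sT_i$ to $\sT_{l-i}$. It therefore
sends $E^\sigma_\mu$ to $E^{w_0\sigma w_0}_{-w_0\mu}$, with the scalar fixed
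by (i). In the notation of \cite{B}, taking $\sigma=\sigma_zw_0$,
$\beta=w_0\fl z$ and $\alpha=w_0\fl y$, this gives
\[
w_0F^{\sigma^{-1}}_\beta(x;q)=\sE[z],\qquad
w_0\overline{E^{\sigma^{-1}}_\alpha(x;q)}=\sE[\one-y].
\]
Part (iii) is now \cite[Proposition 4.4.2, Remark 4.5.6 and Corollary
4.5.7]{B}.

With $f=(f_1,\dots,f_{l-1})$, the same dictionary turns the Cauchy identity
\cite[Theorem 5.1.1]{B} in $l-1$ variables into
\[
\frac{\prod_{i<j}(1-qt\,u_i/v_j)}{\prod_{i\le j}(1-t\,u_i/v_j)}
=\sum_a t^{|a|}\,\sE[a+f](u)\;\sE[\one-a-f](v).
\]
Set $u_i=x_i$ and $v_j=x_{j+1}$. The weight $(a,0)$ has its smallest entry
last, and $(0,-a)$ has its largest entry first. So the factorization in
\cite[Lemma 4.3.4]{B} identifies the two factors with those in (ii).
\end{proof}

\section{The affine braid group}

\subsection{Generators}

The extended affine braid group $\BB$ of $\GL_l$ is generated by
$T_1,\dots,T_{l-1}$, subject to the braid relations, and by elements
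$\theta_\mu$ for $\mu\in\ZZ^l$, subject to
\[
\theta_\mu\theta_\nu=\theta_{\mu+\nu},\qquad
T_i\theta_\mu=\theta_\mu T_i\ \text{ if }\mu_i=\mu_{i+1},\qquad
T_i\theta_{\eps_{i+1}}T_i=\theta_{\eps_i}.
\]
Let $\gamma\in S_l$ be the cycle with $\gamma(1)=l$ and $\gamma(j)=j-1$ for
$j>1$. Put $\pi=\theta_{\eps_1}T_\gamma^{-1}$. The \emph{positive} braids form
the monoid $\BB^+$ generated by $T_1,\dots,T_{l-1}$, $\pi$ and $\pi^{-1}$.

\begin{lemma}\label{lem:pi}
If $w\in S_l$ and $w(i)=1$, then $T_w\,\theta_{\eps_i}T_{\gamma w}^{-1}=\pi$.
\end{lemma}

\begin{proof}
This holds for $w=1$. Suppose $w(j)<w(j+1)$, and replace $w$ by $ws_j$. If
$j\ne i$, then both $T_w$ and $T_{\gamma w}$ gain a factor $T_j$ on the right,
and $T_j$ commutes with $\theta_{\eps_i}$. If $j=i$, then
$T_{\gamma w}=T_{\gamma ws_i}T_i$. The new expression is then
$T_wT_i\theta_{\eps_{i+1}}T_iT_{\gamma w}^{-1}$, which equals the old one.
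\end{proof}

\begin{lemma}\label{lem:orbit}
Let $\BB$ act on a set containing an element $o$ fixed by every $T_i$. Put
$o_\mu=T_w\theta_{\mu_+}o$, where $w\mu_+=\mu$. This does not depend on $w$,
and
\[
T_i\,o_\mu=o_{s_i\mu}\ \text{ if }\mu_i\ge\mu_{i+1},\qquad
\pi\,o_\mu=o_{(\mu_l+1,\mu_1,\dots,\mu_{l-1})}.
\]
\end{lemma}

\begin{proof}
Independence holds because $T_j$ fixes $\theta_{\mu_+}o$ whenever $s_j$ fixes
$\mu_+$. If $\mu_i\ge\mu_{i+1}$, we can choose $w$ with $s_iw>w$, which gives
the first formula. For the second, choose $w$ so that $i=w^{-1}(l)$ is the
first index in its block of equal entries of $\mu_+$. Then $\mu_++\eps_i$ is
dominant, and $\pi T_w=T_{\gamma^{-1}w}\theta_{\eps_i}$ by Lemma \ref{lem:pi}.
\end{proof}

\subsection{Wall crossing}

For generic $z$, define $g_z=\theta_{-\fl z}T_{\sigma_z}^{-1}$.

\begin{lemma}\label{lem:wall}
Let $z,z'$ be generic points separated by exactly one wall.

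(i) If the wall is $z_i=\text{const}$ and $z_i<z_i'$, then $g_z=g_{z'}\pi$.

(ii) If the wall is $z_i-z_j=\text{const}$, where $i<j$ and
$z_i-z_j<z_i'-z_j'$, then $g_z=g_{z'}T_k$ for $k=\sigma_z(i)$.
\end{lemma}

\begin{proof}
In (i) we have $\fl{z'}=\fl z+\eps_i$, $\sigma_{z'}(i)=1$ and
$\sigma_z=\gamma\sigma_{z'}$, so Lemma \ref{lem:pi} applies. In (ii) we have
$\fl{z'}=\fl z$, $\sigma_z(j)=k+1$ and $\sigma_{z'}=s_k\sigma_z>\sigma_z$.
\end{proof}

\begin{cor}\label{cor:positive}
(i) If $z,z'$ are generic and $z'-z$ is dominant, then
$g_{z'}^{-1}g_z\in\BB^+$.

(ii) If $\lambda\in\ZZ^l$ is dominant and $v(i)<v(i+1)$ whenever
$\lambda_i=\lambda_{i+1}$, then $\theta_\lambda T_v^{-1}\in\BB^+$.
\end{cor}

\begin{proof}
For (i), perturb the endpoints so that $z'-z$ is strictly decreasing and the
segment from $z$ to $z'$ meets one wall at a time. Each crossing contributes
$\pi^{\pm1}$ or some $T_k$. For (ii), choose generic $c\in(0,1)^l$ with
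$\sigma_c=v$. Apply (i) to $z=c-\lambda$ and $z'=\epsilon(1,2,\dots,l)$ for
small $\epsilon>0$. Here $g_z=\theta_\lambda T_v^{-1}$ and $g_{z'}=1$.
\end{proof}

\section{The generalized shuffle theorem}

\subsection{Walks}

Fix a generic convex sequence $\xi$.

\begin{defn}
A \emph{walk} $W$ begins with a choice of $a\in\NN^{l-1}$. A point $z$ starts
at $(a,0)+f^+$ and moves with velocity $p$ for one unit of time. Whenever
$z_j-z_i$ is a positive integer for some $i<j$, the walk may \emph{exchange}
the values of $z_i$ and $z_j$. The \emph{gap} of such an exchange is
\[
\#\{r: i<r<j,\ z_i<z_r<z_j\},
\]
computed just before it is made. Let $z(W)$ be the final point, and put
$y(W)=(0,a)+f^-$. The walk is \emph{admissible} if $z(W)-y(W)\in\NN^l$.

Let $e(W)$ be the number of exchanges and $m(W)$ the sum of their gaps. Put
$a(W)=|a|$. For admissible $W$, put $h(W)=h(y(W),z(W))$ and
$\Gc_W=\Gc_{y(W),z(W)}$.
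\end{defn}

Exchanges do not change $z$ modulo $\ZZ^l$, so $z(W)-y(W)$ is always integral.
A walk without exchanges is admissible exactly when
$(0,a)$ is at most $\bb+(a,0)$ in each coordinate. For a curve, this says that
$a$ lists the column areas between the highest path and another path below it.
The numbers $y_i$ and $z_i$ are then the vertical distances from the curve to
the two ends of the $i$-th south run.

An exchange cannot increase $z_{k+1}+\dots+z_l$. Hence an admissible walk has
$a_k\le b_{k+1}+\dots+b_l$ for all $k$, and there are finitely many admissible
walks.

\begin{lemma}\label{lem:Ewall}
In case (i) of Lemma \ref{lem:wall} we have $x_i\,\sE[z]=\sE[z']$.

In case (ii), put $\mu=\fl z$. If $\mu_i\ge\mu_j$, then $\sE[z]=\sE[z']$. If
$\mu_i<\mu_j$, then
\[
\sE[z]=\sE[z']+(1-q)\,q^m\,\sE[z''].
\]
Here $z''$ is obtained from $z'$ by exchanging the integer parts of $z'_i$ and
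$z'_j$, and $m$ is the gap of this exchange at the wall.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_z$ and $\sigma'=\sigma_{z'}$. By \eqref{e:hecke}, the
group $\BB$ acts on non-zero Laurent polynomials modulo powers of $q$, through
$T_i\mapsto\sT_i$ and $\theta_\mu\mapsto x^\mu$. Lemma \ref{lem:orbit} applies
with $o=1$ and $o_\mu=\sE_\mu$. In case (i) it gives, up to powers of $q$,
\[
x^{-\fl z}\sE[z]=g_z\sE_{\sigma\fl z}=g_{z'}\pi\,\sE_{\sigma\fl z}
=g_{z'}\sE_{\sigma'\fl{z'}}=x^{-\fl{z'}}\sE[z'].
\]
Both ends have constant term $1$, so they are equal.

In case (ii), $\sT_\sigma^{-1}=\sT_{\sigma'}^{-1}\sT_k$, and the entries of
$\sigma\mu$ in positions $k,k+1$ are $\mu_i,\mu_j$. If $\mu_i\ge\mu_j$, then
$\sT_k\sE_{\sigma\mu}=\sE_{\sigma'\mu}$ and $c(\sigma',\mu)=c(\sigma,\mu)$, as
required. If $\mu_i<\mu_j$, put $\mu''=\fl{z''}$. The quadratic relation gives
\[
\sT_k\sE_{\sigma\mu}=q\,\sE_{\sigma'\mu}+(1-q)\,\sE_{\sigma'\mu''},
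\]
and $c(\sigma',\mu)=c(\sigma,\mu)+1$.

It remains to show that $c(\sigma,\mu)-c(\sigma',\mu'')=m$. The list of pairs
$(\sigma'(r),\mu''_r)$ is the list $(\sigma(r),\mu_r)$ with positions $i$ and
$j$ transposed. Only indices $i<r<j$ contribute to the difference. Such an
index contributes $1$ if $\sigma(r)<k$ and $\mu_i<\mu_r\le\mu_j$, or if
$\sigma(r)>k+1$ and $\mu_i\le\mu_r<\mu_j$. Otherwise it contributes $0$. On
the wall, these conditions say exactly that $z_i<z_r<z_j$.
\end{proof}

\subsection{Shuffle theorem for paths under a convex curve}

\begin{thm}\label{thm:shuffle}
Let $\bb$ come from a generic convex sequence $\xi$. Then
\[
\omega(D_\bb\cdot 1)=\sum_W t^{a(W)}q^{h(W)+m(W)}(1-q)^{e(W)}\,
\Gc_W(X;q^{-1}),
\]
where $W$ ranges over the admissible walks.
\end{thm}

\begin{proof}
Fix $a$, and apply Lemma \ref{lem:Ewall} at each wall met by a walk. Since $p$
is dominant, all walls $z_i-z_j=\text{const}$ are crossed in the direction
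assumed in the lemma. The net number of upward crossings of walls
$z_i=\text{const}$ is $\fl{f_i+p_i}=b_i$, whatever exchanges are made.
Therefore
\[
x^\bb\,\sE[(a,0)+f^+]=\sum_W q^{m(W)}(1-q)^{e(W)}\,\sE[z(W)],
\]
summed over all walks that begin with $a$. Multiply Proposition
\ref{prop:B}(ii) by $x^\bb$, substitute this expansion, and apply
$\mathbf H_q(-)_{\pol}$. By \eqref{e:DH} and Proposition \ref{prop:B}(iii), we
obtain the theorem in $l$ variables. This suffices, since both sides involve
only $s_\lambda$ with $\ell(\lambda)\le l$.
\end{proof}

\begin{example}
Take $\xi=(4.8,\,2.3,\,1.4,\,0.5)$, so that $\bb=(2,1,1)$. There are six
admissible walks. Five are the lattice paths. The sixth has $a=(0,1)$ and
exchanges $z_1$ with $z_2$ at time $1/16$. The two walks with $a=(0,1)$
contribute $t$ times
\[
(q^2s_4+qs_{31}+s_{22})+(1-q)(qs_4+s_{31})=qs_4+s_{31}+s_{22}.
\]
The total is
\[
s_{211}+(q+t)s_{22}+(q+t+q^2+qt+t^2)s_{31}+(q^3+q^2t+qt^2+t^3+qt)s_4.
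\]
\end{example}

\subsection{Relation to the theorem for lines}

Consider a line of irrational slope, as in \eqref{e:line}. Raise it slightly
so that it contains no lattice point in the first quadrant. For $i<l$ let
$\xi_i$ be its height at $x=i$, and take $\xi_l>0$ small and generic. Then
$p_1=\dots=p_{l-1}\ge p_l$.

For $i<j<l$, the difference $z_j-z_i$ is a constant non-integer. The
difference $z_l-z_i$ starts below $1$ and does not increase. So no exchange
can occur, and the admissible walks are the lattice paths $\lambda$. We have
$\Gc_W=\Gc_{\nu(\lambda)}$, and $h(W)=\dinv_p(\lambda)$ by
\cite[Proposition 5.4.4]{B}. Thus Theorem \ref{thm:shuffle} contains
\eqref{e:line}.

\section{Coherent sheaves on the Springer resolution}\label{s:sheaves}

\subsection{Reminder on the braid group action}

Let $G=\GL_n(\CC)$. Let $B$ be the group of lower triangular matrices, with
Lie algebra $\mathfrak b$ and nilradical $\nn$. The weights of $\nn^*$ are
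$\eps_i-\eps_j$ for $i<j$. Put
\[
\Dc_n=D^b\mathrm{Coh}^B(\nn)\simeq D^b\mathrm{Coh}^G(G\times_B\nn).
\]
All functors are derived. We write $\Oc(\mu)$ for the line bundle of weight
$\mu$, $M^\vee$ for the dual of $M$, and $\Gamma(M)$ for the complex of
$G$-modules $R\Gamma(G\times_B\nn,M)$. We use two standard facts:
\begin{gather}
H^i\Gamma(\Oc(\lambda))=0\quad\text{for $i>0$ and $\lambda$ dominant},
\label{e:broer}\\
\Hom^\bullet(\Oc(\mu),\Oc(\nu))=0\ \text{ unless }\nu\le\mu,\qquad
\Hom^\bullet(\Oc(\mu),\Oc(\mu))=\CC.\label{e:homs}
\end{gather}
See \cite{Br} and \cite[\S2.4]{MR}. For dominant $\lambda$, let
$\Dc_{<\lambda}$ and $\Dc_{\le\lambda}$ be the triangulated subcategories
generated by the $\Oc(\nu)$ with $\nu_+<\lambda$ and $\nu_+\le\lambda$,
respectively. The symbol $\equiv$ denotes isomorphism in a quotient category.

A point of $G\times_B\nn$ is a flag together with an endomorphism $X$ that
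strictly preserves it. Let $Z_i$ be the variety of pairs of such points with
the same $X$ and with flags agreeing except possibly at the step indexed by
$s_i$. Let $T_i$ be the functor $\mathrm{pr}_{1*}\mathrm{pr}_2^*$ defined by
$Z_i$, and let $\theta_\mu=\Oc(\mu)\otimes-$.

\begin{prop}[Riche, Bezrukavnikov--Riche \cite{R,BR}; see
{\cite[\S3.1]{MR}}]\label{prop:BR}
\leavevmode

(i) These functors are equivalences and satisfy the relations of $\BB$ up to
isomorphism.

(ii) There is a functor $\Phi_i$ with distinguished triangles
$\Phi_iM\to T_iM\to M$ and $M\to T_i^{-1}M\to\Phi_iM$.

(iii) The functors $T_i^{\pm1}$ preserve $\Dc_{<\lambda}$ and
$\Dc_{\le\lambda}$. If $\mu_i=\mu_{i+1}$, then $T_i\Oc(\mu)\cong\Oc(\mu)$. If
$\mu_i<\mu_{i+1}$, then $T_i\Oc(\mu)\equiv\Oc(s_i\mu)$ modulo $\Dc_{<\mu_+}$.
\end{prop}

By (ii), for every $M$,
\begin{equation}\label{e:quad}
\begin{aligned}
&T_iM\text{ is an iterated extension of }T_i^{-1}M,\ M[1],\ M;\\
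&T_i^{-1}M\text{ is an iterated extension of }M,\ M[-1],\ T_iM,
\end{aligned}
\end{equation}
with each object used once. The projection formula and the symmetry of $Z_i$
give a natural isomorphism
\begin{equation}\label{e:adjoint}
\Gamma(T_iM\otimes N)\cong\Gamma(M\otimes T_iN).
\end{equation}
Taking $N=\Oc$ gives $\Gamma(T_iM)\cong\Gamma(M)$. Taking $G$-invariants and
applying Yoneda's lemma gives $(T_iM)^\vee\cong T_i^{-1}(M^\vee)$.

\subsection{Standard and costandard objects}\label{ss:exotic}

For $\mu=w\mu_+=v\mu_-$, define
\[
\nabla_\mu=T_w\Oc(\mu_+),\qquad \Delta_\mu=T_v\Oc(\mu_-).
\]
Lemma \ref{lem:orbit} applies to the objects $\nabla_\mu$. In the same way,
$\Delta_\mu$ does not depend on $v$, and $T_i\Delta_\mu\cong\Delta_{s_i\mu}$
if $\mu_i\le\mu_{i+1}$.

\begin{lemma}\label{lem:positive}
If $g\in\BB^+$, then $H^i\Gamma(g\nabla_\mu)=0$ for all $i>0$.
\end{lemma}

\begin{proof}
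Let $\mathcal U$ be the class of iterated extensions of objects
$\nabla_\nu[k]$ with $k\ge0$. Since
$\Gamma(\nabla_\nu)\cong\Gamma(\Oc(\nu_+))$, the vanishing holds on
$\mathcal U$ by \eqref{e:broer}. So it is enough to show that $\BB^+$
preserves $\mathcal U$.

By Lemma \ref{lem:orbit}, $\pi$ permutes the $\nabla_\nu$, and
$T_i\nabla_\nu\cong\nabla_{s_i\nu}$ if $\nu_i\ge\nu_{i+1}$. If
$\nu_i<\nu_{i+1}$, then \eqref{e:quad} makes $T_i\nabla_\nu$ an iterated
extension of $\nabla_{s_i\nu}$, $\nabla_\nu[1]$ and $\nabla_\nu$.
\end{proof}

Let $\NN^n_d=\{a\in\NN^n:|a|=d\}$, and let $\Pc_d$ be the triangulated
subcategory generated by the $\Oc(a)$ for $a\in\NN^n_d$. It is preserved by
each $T_i^{\pm1}$. Put $\coinv(a)=\#\{i<j:a_i<a_j\}$. Choose a total order
$\prec$ on $\NN^n_d$ such that $a\prec a'$ if $a_+<a'_+$, or if $a_+=a'_+$ and
$\coinv(a)<\coinv(a')$.

The next lemma is essentially in \cite{Be,MR}. We prove it in the form we
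need.

\begin{lemma}\label{lem:exotic}
(i) For $a\in\NN^n_d$, we have $\Delta_a\equiv\Oc(a)\equiv\nabla_a$ modulo the
subcategory generated by the $\Oc(c)$ with $c\prec a$.

(ii) The space $\Hom^\bullet(\Delta_\mu,\nabla_\nu)$ is $\CC$, in degree $0$,
if $\mu=\nu$, and is zero otherwise.
\end{lemma}

\begin{proof}
Proposition \ref{prop:BR}(iii) gives $\Delta_\mu\equiv\Oc(\mu)$ modulo
$\Dc_{<\mu_+}$. Together with \eqref{e:quad}, it also shows that if
$\mu_i>\mu_{i+1}$, then $T_i\Oc(\mu)\equiv\Oc(s_i\mu)$ modulo $\Oc(\mu)$ and
$\Dc_{<\mu_+}$. Thus, modulo $\Dc_{<\mu_+}$, applying $T_i$ raises by at most
one the value of $\coinv$ on the line bundles that occur. Induction on
$\coinv(a)$ now proves (i).

We prove (ii) for all $\mu$ by induction on $\coinv(\nu)$. First let $\nu$ be
dominant, so that $\nabla_\nu=\Oc(\nu)$. If $\mu_+\not\ge\nu$, the space
vanishes by \eqref{e:homs}, because $\Delta_\mu\in\Dc_{\le\mu_+}$. If
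$\mu_+=\nu$, it equals $\Hom^\bullet(\Oc(\mu),\Oc(\nu))$, which is as claimed.
If $\mu_+>\nu$, write it as $\Hom^\bullet(\Oc(\mu_-),T_v^{-1}\Oc(\nu))$. The
second object lies in $\Dc_{\le\nu}$. Since $\kappa\le\mu_-$ implies
$\kappa_+\ge\mu_+$, the space again vanishes by \eqref{e:homs}.

Now suppose $\nu_i<\nu_{i+1}$. The space is
$\Hom^\bullet(T_i^{-1}\Delta_\mu,\nabla_{s_i\nu})$. If $\mu_i\ge\mu_{i+1}$,
then $T_i^{-1}\Delta_\mu\cong\Delta_{s_i\mu}$. Otherwise, $T_i^{-1}\Delta_\mu$
is an iterated extension of $\Delta_{s_i\mu}$ and two shifts of $\Delta_\mu$.
Those shifts contribute nothing, by induction, because $\mu\ne s_i\nu$. In
both cases we obtain $\Hom^\bullet(\Delta_{s_i\mu},\nabla_{s_i\nu})$.
\end{proof}

\subsection{Cauchy filtration}

Let $B\times B$ act on $\nn\times\nn\times\mathfrak b$ by
\[
(g',g'')\cdot(X',X'',A)=(g'X'g'^{-1},\,g''X''g''^{-1},\,g''Ag'^{-1}).
\]
Let $\Qc=\CC[X',X'',A]\otimes\bigwedge(\zeta_{ij}:i>j)$ be the Koszul complex
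with $d\zeta_{ij}=(X''A-AX')_{ij}$. Both $A_{ij}$ and $\zeta_{ij}$ have weight
$(\eps_j,-\eps_i)$. Let $\Qc_d$ be the part of total degree $d$ in these
variables. It is a bounded complex of equivariant vector bundles on
$\nn\times\nn$. It lies in the triangulated category $\mathcal R_d$ generated
by the $\Oc(a)\boxtimes\Oc(-a')$ with $a,a'\in\NN^n_d$.

The next proof lifts the constant term argument of \cite[Theorem 5.1.1]{B}.

\begin{lemma}\label{lem:reproduce}
For $M,N\in\Pc_d$ we have
$\Hom^\bullet(M\boxtimes N^\vee,\Qc_d)\cong\Hom^\bullet(M,N)$.
\end{lemma}

\begin{proof}
The left side is $H^\bullet(B\times B,(M^\vee\boxtimes N)\otimes\Qc)$, since
the scalars in the second factor act non-trivially on the summands coming from
$\Qc_{d'}$ with $d'\ne d$.

Put $\Qc^\circ=\Qc[(\det A)^{-1}]$. This complex resolves the structure sheaf
of the variety $\{A\in B,\ X''=AX'A^{-1}\}$. The quotient of that variety by
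$B\times B$ is the stack $\nn/B$, mapping diagonally to the two factors. So
replacing $\Qc$ by $\Qc^\circ$ gives the right side.

It remains to show that this replacement does not change the cohomology. We
may assume that $M$ and $N$ are line bundles. It is then enough to show, for
$a\in\NN^n$, that
\[
\Qc\otimes\CC_a\longrightarrow\Qc^\circ\otimes\CC_a
\]
induces an isomorphism on the cohomology of the second copy of $B$. We use
induction on $n$.

First invert $A_{11}$. For the second torus, $A_{11}$ is the only generator of
$\Qc$ whose weight has negative first coordinate. Hence every weight of
$(\Qc[A_{11}^{-1}]/\Qc)\otimes\CC_a$ has positive first coordinate. The
cohomology of a $B$-module $V$ is computed by the weight zero part of
$\bigwedge\nn^*\otimes V$, so this quotient has no cohomology.

Where $A_{11}\ne0$, the second copy of $B$ acts transitively on the possible
first columns of $A$. The stabilizer of the column $(1,0,\dots,0)$ is the
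Borel subgroup of $\GL_{n-1}$. We may therefore pass to this subgroup and to
the slice $A=1\oplus A_1$. On the slice, the equations
$(X''A-AX')_{i1}=0$ eliminate the first column of $X''$. The remaining
equations define the complex $\Qc$ for $n-1$, with the first column of $X'$ as
extra free variables. The character $a$ restricts to $(a_2,\dots,a_n)$. By
induction, inverting $\det A_1$ does not change the cohomology.
\end{proof}

\begin{prop}\label{prop:filtration}
For every $\tau\in S_n$, the complex $\Qc_d$ is an iterated extension of the
objects
\[
T_\tau^{-1}\nabla_a\boxtimes(T_\tau^{-1}\Delta_a)^\vee,\qquad a\in\NN^n_d.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:exotic}(i), the three families $\Oc(c)$, $\Delta_c$ and
$\nabla_c$, for $c\prec a$, generate the same subcategory. By part (ii) it
follows that
\[
\Hom^\bullet(\nabla_c,\nabla_a)=0=\Hom^\bullet(\Delta_a,\Delta_c)
\qquad(c\prec a),
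\]
and that $\Hom^\bullet(\nabla_a,\nabla_a)=\Hom^\bullet(\Delta_a,\Delta_a)=\CC$.
These relations persist after applying the autoequivalence $S=T_\tau^{-1}$ of
$\Pc_d$.

By the K\"unneth formula, the objects
$E_{a,a'}=S\nabla_a\boxtimes(S\Delta_{a'})^\vee$, ordered lexicographically,
form an exceptional sequence generating $\mathcal R_d$. Hence $\Qc_d$ is an
iterated extension of objects $E_{a,a'}\otimes V_{a,a'}$, one for each pair
$(a,a')$, where $V_{a,a'}$ is a graded vector space. Lemmas
\ref{lem:exotic}(ii) and \ref{lem:reproduce} give
\[
V_{a,a'}=\Hom^\bullet(S\Delta_a\boxtimes(S\nabla_{a'})^\vee,\Qc_d)
=\Hom^\bullet(\Delta_a,\nabla_{a'}).
\]
This is $\CC$ in degree $0$ if $a=a'$, and zero otherwise.
\end{proof}

\subsection{The vanishing theorem}

From now on $G,B,\nn$ refer to $\GL_l$, and $n=l-1$. Let
\[
\Kc=\CC[\nn\times\nn]\otimes\textstyle\bigwedge[\nn,\nn]^*
\]
be the Koszul complex of the equation $[X,Y]=0$, regarded as taking values in
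$[\nn,\nn]$. It lies in cohomological degrees $\le0$. Its part $\Kc_d$ of
degree $d$ in $Y$ is an object of $\Dc_l$. Put
\[
H^i(\bb)=\bigoplus_d H^i\Gamma(\Kc_d\otimes\Oc(\bb)).
\]
This is a $G$-module, bigraded by the degrees in $X$ and $Y$, which we record
by $q$ and $t$. The Euler characteristic of a line bundle on $G/B$ is given by
Weyl's formula, so
\begin{equation}\label{e:euler}
\Hc_\bb=\sum_i(-1)^i\,\mathrm{ch}_{q,t}\,H^i(\bb).
\end{equation}

\begin{thm}\label{thm:vanishing}
If $\bb\in\ZZ^l$ is convex, then $H^i(\bb)=0$ for all $i>0$.
\end{thm}

\begin{proof}
Let $\rho_1$ and $\rho_2$ be the smooth maps from $\nn/B$ to the corresponding
stack for $\GL_n$, given by the upper left and lower right $n\times n$
corners. Then $\rho_1^*\Oc(\mu)=\Oc(\mu,0)$ and
$\rho_2^*\Oc(\mu)=\Oc(0,\mu)$. The fiber of $\mathrm{pr}_1$ on $Z_i$ consists
of the lines killed by the $2\times2$ block of $X$ in positions $i,i+1$. So
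flat base change gives
\[
\rho_1^*T_i\cong T_i\rho_1^*,\qquad \rho_2^*T_i\cong T_{i+1}\rho_2^*.
\]
For $w\in S_n$, write $w_1=w\times1$ and $w_2=1\times w$ in $S_l$.

Let $X'$ and $X''$ be the two corners of $X$, and put $A_{ij}=Y_{i+1,j}$. Then
$[X,Y]_{i+1,j}=(X''A-AX')_{ij}$, so $\Kc_d=(\rho_1,\rho_2)^*\Qc_d$.

Choose a generic convex $\xi$ giving $\bb$, and let
$\tau=\sigma_{(f_1,\dots,f_n)}\in S_n$. By Proposition \ref{prop:filtration},
it suffices to prove the vanishing for each complex
\[
\Gamma_a=\Gamma\bigl(\rho_2^*(T_\tau^{-1}\Delta_a)^\vee\otimes\Oc(\bb)\otimes
\rho_1^*T_\tau^{-1}\nabla_a\bigr),\qquad a\in\NN^n.
\]
Since $a\ge0$, the weights $(a_+,0)$ and $\lambda=(0,-a_-)$ are dominant.
Writing $a=va_-$, we have
\[
\rho_1^*T_\tau^{-1}\nabla_a=T_{\tau_1}^{-1}\nabla_{(a,0)},\qquad
\rho_2^*(T_\tau^{-1}\Delta_a)^\vee=T_{\tau_2^{-1}}T_{v_2^{-1}}^{-1}\Oc(\lambda).
\]
Move the braids off $\Oc(\lambda)$ using \eqref{e:adjoint}. This gives
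\[
\Gamma_a\cong\Gamma\bigl(\theta_\lambda T_{v_2}^{-1}\cdot
T_{\tau_2}\theta_\bb T_{\tau_1}^{-1}\cdot\nabla_{(a,0)}\bigr).
\]

Write $\sigma_{f^+}=u\tau_1$ and $\sigma_{f^-}=u'\tau_2$. Then $u$ is minimal
in its coset $u(S_n\times1)$, and $u'$ is minimal in $u'(1\times S_n)$. Since
$\bb+f^--f^+=p$ is dominant, Corollary \ref{cor:positive}(i) shows that
\[
g=g_{\bb+f^-}^{-1}\,g_{f^+}=T_{u'}T_{\tau_2}\theta_\bb T_{\tau_1}^{-1}T_u^{-1}
\]
is positive. Therefore
\[
\Gamma_a\cong\Gamma\bigl(\theta_\lambda T_{u'v_2}^{-1}\cdot g\,T_u\,
\nabla_{(a,0)}\bigr).
\]

Finally, factor $u'v_2=v'w'$, where $w'$ stabilizes $\lambda$ and $v'$ is a
minimal coset representative. Then
$\theta_\lambda T_{u'v_2}^{-1}=T_{w'}^{-1}\cdot\theta_\lambda T_{v'}^{-1}$. The
factor $T_{w'}^{-1}$ does not change $\Gamma$, and
$\theta_\lambda T_{v'}^{-1}$ is positive by Corollary \ref{cor:positive}(ii).
Lemma \ref{lem:positive} completes the proof.
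\end{proof}

\section{The positivity conjecture}

\subsection{The positive range}

\begin{thm}\label{thm:positive}
Let $\bb\in\ZZ^l$ be convex.

(i) If $l\le5$, then $\Hc_\bb=\mathrm{ch}_{q,t}\,H^0(\bb)$. In particular, all
Schur coefficients of $\omega(D_\bb\cdot1)$ lie in $\NN[q,t]$.

(ii) For every $l$, the coefficients of $t^0$, $t^1$ and $t^2$ in
$\omega(D_\bb\cdot1)$ are Schur positive.
\end{thm}

\begin{proof}
If $\Kc_d$ is exact in negative degrees, then $\Gamma(\Kc_d\otimes\Oc(\bb))$
has no cohomology in negative degrees. By Theorem \ref{thm:vanishing} and
\eqref{e:euler}, the coefficient of $t^d$ in $\Hc_\bb$ is then the character
of a graded $G$-module. In view of \eqref{e:DH}, it is enough to prove this
exactness. It holds over any open set of $\nn$ above which the variety
\[
C=\{(X,Y)\in\nn\times\nn:[X,Y]=0\}
\]
has dimension at most $2\dim\nn-\dim[\nn,\nn]=\dim\nn+l-1=\dim B-1$, because
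the equations then form a regular sequence.

For $l\le5$, the group $B$ has finitely many orbits on $\nn$, by a theorem of
Kashin \cite{K}; see also \cite{GR}. Let $\mathfrak b^X$ and $\nn^X$ denote
the centralizers of $X$. The part of $C$ above the orbit of $X$ has dimension
\[
\dim B-\dim\mathfrak b^X+\dim\nn^X\le\dim B-1,
\]
since $\mathfrak b^X$ contains the scalars. This proves (i).

For (ii) we may assume $l\ge6$. Let $U\subset\nn$ be the open set of elements
of Jordan type $(l)$ or $(l-1,1)$. The elements not of type $(l)$ form the
hyperplanes $X_{i+1,i}=0$, and a general point of each hyperplane has type
$(l-1,1)$. So $\nn\setminus U$ has codimension at least $2$.

For type $(l)$ we have $\dim\nn^X=l-1$. For type $(l-1,1)$, the centralizer in
$\mathfrak{gl}_l$ has dimension $l+2$ and contains a two-dimensional
diagonalizable subalgebra, so $\dim\nn^X\le l$. Hence $C$ has the required
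dimension above $U$.

For $d\le2$, the complex $\Kc_d$ has the form $0\to F_2\to F_1\to F_0$, with
each $F_i$ a free $\CC[\nn]$-module. It is exact at $F_2$ and $F_1$ over $U$.
Restriction to $U$ is bijective on sections of free modules, so it is exact
there over all of $\nn$.
\end{proof}

\subsection{A sum over tableaux}\label{ss:tableaux}

Let $C_\bb(q,t)$ be the coefficient of $s_{(|\bb|)}$ in $\omega(D_\bb\cdot1)$.
We use plethystic notation, with $\Omega=\sum_kh_k$. By
\cite[Proposition 7.2.1]{B},
\begin{equation}\label{e:CT}
C_\bb=\langle z^0\rangle\,z^\bb\prod_{j=1}^l\Omega[A_j/z_j],\qquad
A_j=1+qt\,z_{j-1}-(1-q)(1-t)\sum_{i<j}z_i,
\end{equation}
where $z_0=0$ and $\langle z^0\rangle$ denotes the constant term.

Identify the box in column $i+1$ and row $j+1$ of a Young diagram with the
monomial $q^it^j$. A standard tableau is then a sequence of monomials
$z_1=1,z_2,z_3,\dots$. If $z_1,\dots,z_{j-1}$ is a standard tableau, the
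expression for $A_j$ telescopes to
\begin{equation}\label{e:corners}
A_j=\sum_{w\text{ addable}}w\;-\;qt\sum_{w\text{ removable},\ w\ne z_{j-1}}w.
\end{equation}
The following is a variant of the tableau formula in \cite{GN,GHRS}.

\begin{lemma}\label{lem:tableaux}
For $\bb\in\NN^l$,
\[
C_\bb=\sum_T z_1^{b_1}\cdots z_{l-1}^{b_{l-1}}\,\wt(T)\,h_{b_l}[A_l],\qquad
\wt(T)=\prod_{j=1}^{l-1}\Omega[A_j/z_j-1],
\]
summed over the standard tableaux $T=(z_1,\dots,z_{l-1})$ with $l-1$ boxes.
\end{lemma}

\begin{proof}
Take the constant terms in \eqref{e:CT} in the order $z_l,z_{l-1},\dots,z_1$.
This produces polynomials $P_j(z_1,\dots,z_j)$ with $P_{l-1}=h_{b_l}[A_l]$ and
$P_0=C_\bb$. The polynomial $P_{j-1}$ is obtained from $z_j^{b_j}P_j$ by
replacing each power $z_j^k$ with $h_k[A_j]$.

Suppose $z_1,\dots,z_{j-1}$ is a standard tableau. The positive terms in
\eqref{e:corners} are distinct and outnumber the negative terms. Partial
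fractions therefore give
\[
h_k[A_j]=\sum_{w\text{ addable}}w^k\,\Omega[A_j/w-1]\qquad(k\ge0).
\]
Thus $P_{j-1}=\sum_w w^{b_j}\,\Omega[A_j/w-1]\,P_j(z_1,\dots,z_{j-1},w)$.
Apply this for $j=1,\dots,l-1$.
\end{proof}

\subsection{A counterexample}\label{ss:counter}

\begin{thm}\label{thm:negative}
Let $N\ge41$ and $\bb=(5N,4N,3N,2N,N,1)$. The coefficient of
$q^{9N-32}t^{4N+36}$ in $C_\bb(q,t)$ is $-22$. Consequently,
\cite[Conjecture 7.1.1]{B} is false for every $l\ge6$.
\end{thm}

\begin{proof}
Put $t=qy$, and expand each term of Lemma \ref{lem:tableaux} in
$\mathbb Q((y))((q))$. We want the coefficient of $q^{13N+4}y^{4N+36}$. The
tableaux have five boxes, and $h_{b_6}[A_6]=A_6$. We write $\deg$ for the
total degree in $q,t$, which is now the exponent of $q$.

\smallskip
\emph{Step 1: reduction to twelve tableaux.} The series $\wt(T)A_6$ has no
negative powers of $q$. Indeed, this is true of $A_6$, and of $1/(1-m)$ for
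any monomial $m\ne1$. By \eqref{e:corners}, a numerator factor $1-qt\,w/z_j$
of $\wt(T)$ occurs only when $z_1,\dots,z_{j-1}$ has shape $(2,1)$, $(3,1)$ or
$(2,1,1)$. In those cases $\deg w\ge1$ and $\deg z_j\le3$.

The degree of $z_1^{b_1}\cdots z_5^{b_5}$ is
$N\sum_{k=1}^5\deg(z_1\cdots z_k)$. The five summands are at least
$0,1,2,4,6$. So the degree is at least $14N>13N+4$, unless
\[
\{z_2,z_3\}=\{q,t\}\quad\text{and}\quad z_4,z_5\in\{q^2,qt,t^2\}.
\]
For these twelve tableaux it equals $13N$.

\smallskip
\emph{Step 2: reduction to one tableau.} For each of the twelve, define $w$ by
$\{z_4,z_5,w\}=\{q^2,qt,t^2\}$. The recurrence
$A_{j+1}=A_j+(q+t-1)z_j-qt\,z_{j-1}$ gives
\begin{gather*}
A_2=z_2+z_3,\qquad A_3=z_3+z_2^2,\qquad A_4=z_4+z_5+w-qt\,z_2,\\
A_5=z_5+w+(q+t)(z_4-qt),\qquad A_6=w+(q+t)(z_4+z_5-qt)-qt\,z_4.
\end{gather*}
Hence
\begin{gather*}
\wt(T)=\frac{\Omega[R]}{(1-z_3/z_2)(1-z_5/z_4)(1-w/z_4)(1-w/z_5)},\\
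R=\frac{z_2^2}{z_3}-\frac{qt\,z_2}{z_4}+\frac{(q+t)(z_4-qt)}{z_5}.
\end{gather*}
The reciprocal of the denominator is a power series in $y$ alone. Every
monomial in $R$ is $qy^k$ with $k\ge-2$. The polynomial $A_6$ is divisible by
$q^2$ and has no negative powers of $y$. So the coefficient of $q^4$ in
$\wt(T)A_6$ has order at least $-4$ in $y$.

For $T_0=(1,q,t,q^2,qt)$, the monomial $z_1^{b_1}\cdots z_5^{b_5}$ is
$q^{13N}y^{4N}$. For the other eleven tableaux, its exponent of $y$ is at
least $5N$. Since $5N-4>4N+36$, only $T_0$ contributes.

\smallskip
\emph{Step 3: the contribution of $T_0$.} Here $R=2q/y-2qy$, and
\[
\wt(T_0)A_6=\frac{1}{(1-y)^3(1-y^2)}\cdot\frac{(1-qy)^2}{(1-q/y)^2}\cdot
\bigl(q^2y^2+q^3(1+y)-q^4y\bigr).
\]
The middle factor is $1+2(y^{-1}-y)q+(3y^{-2}-4+y^2)q^2+\cdots$. The
coefficient of $q^4$ in the product is therefore
\begin{equation}\label{e:series}
\frac{2y^{-1}+5-y^2}{(1-y)^3}-\frac{y}{(1-y)^3(1-y^2)}.
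\end{equation}
The coefficient of $y^{36}$ in \eqref{e:series} is
\[
2\binom{39}2+5\binom{38}2-\binom{36}2-\sum_{j=1}^{18}\binom{2j+1}2
=4367-4389=-22.
\]

\smallskip
The vector $\bb$ is decreasing, so it comes from a convex curve. Appending
zeros preserves this property and does not change $D_\bb\cdot1$. This gives a
counterexample for each $l\ge6$.
\end{proof}

The same proof shows that, for $0\le 2r<N-4$, the coefficient of
$q^{9N+4-2r}t^{4N+2r}$ is
\[
12r^2+26r+11-\frac{r(r+1)(4r+5)}{6}.
\]
So the coefficients of $C_\bb$ are unbounded below already for $l=6$. The
trailing zeros are not essential either: since
$\Hc_{\bb+\one}=x_1\cdots x_l\,\Hc_\bb$, adding $\one$ gives counterexamples
to Schur positivity with all entries positive.

\subsection{Relation to previous conjectures}\label{ss:previous}

Theorems \ref{thm:positive} and \ref{thm:negative} combine as follows.

\begin{cor}
Each of the following statements is true if and only if $l\le5$.

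(i) {\rm (\cite[Conjecture 7.1.1]{B})} For every convex curve spanning $l$
columns, $\omega(D_\bb\cdot1)$ is Schur positive.

(ii) {\rm (Negut's conjecture \cite{GHRS})} For all
$b_1\ge\dots\ge b_l\ge0$, we have $C_\bb(q,t)\in\NN[q,t]$.
\end{cor}

The Schur positivity conjecture of Galashin and Lam \cite{GL} extends (i), so
it also fails in general. Likewise, no Schur positive formula can replace
\eqref{e:curve} for all convex curves. By Theorem \ref{thm:vanishing} and
\eqref{e:euler}, every negative coefficient comes from a group $H^i(\bb)$ with
$i$ odd and negative. Such groups can occur only when $[X,Y]=0$ fails to be a
complete intersection.

\end{document}
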